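# The Kashiwara–Vergne Lie algebra equals the Grothendieck–Teichmüller Lie algebra or grows exponentially faster

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho=1.3247\ldots$ be the real root of $t^3=t+1$, which is the exponential growth rate of the Grothendieck–Teichmüller Lie algebra $\mathfrak{grt}$. We show that a graded Lie algebra lying between $\mathfrak{grt}$ and the Kashiwara–Vergne Lie algebra $\mathfrak{krv}$ either equals $\mathfrak{grt}$ or has dimension at least $\lambda^n$ in every large degree $n$, for some $\lambda>\rho$. The Alekseev–Torossian conjecture, which says that the injections $\mathfrak{grt}\hookrightarrow\mathfrak{ds}\hookrightarrow\mathfrak{krv}$ are isomorphisms, is therefore equivalent to the estimate $\dim\mathfrak{krv}_n\le\rho^{n+o(n)}$ along some sequence of degrees. We also reduce the conjecture to elements satisfying the antisymmetry and hexagon relations. We do not prove the conjecture itself.

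## §1. Background and main statement

Let ${\rm Lie}[x,y]\subset\mathbb Q\langle x,y\rangle$ be the free Lie algebra, and put $z=-x-y$. We write $(p|w)$ for the coefficient of a word $w$ in a polynomial $p$, extended linearly in $w$. If $p$ has no constant term, we write $p=p_xx+p_yy=xp^x+yp^y$. The Poisson bracket is
$$\{\psi,\varphi\}=D_\psi(\varphi)-D_\varphi(\psi)+[\psi,\varphi],\qquad D_\psi(x)=0,\quad D_\psi(y)=[y,\psi].$$
The Lie algebras $\mathfrak{grt}$, $\mathfrak{ds}$ and $\mathfrak{krv}$ are taken to be direct sums of their homogeneous parts of degree $n\ge3$.

**Definition of $\mathfrak{grt}$.** This is the space of $\psi\in{\rm Lie}[x,y]$ satisfying the antisymmetry and hexagon relations
$$\psi(x,y)+\psi(y,x)=0,\qquad \psi(x,y)+\psi(y,z)+\psi(z,x)=0,\tag{1}$$
together with Drinfeld's pentagon relation [4]. It is closed under the Poisson bracket.

**Definition of $\mathfrak{krv}$.** Its degree $n$ part consists of the derivations $x\mapsto[x,h]$, $y\mapsto[y,g]$, where $g,h$ are Lie polynomials of degree $n$ such that, for some constant $c$,
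$$[x,h]+[y,g]=0,\qquad tr(h_xx+g_yy)=c\,tr\bigl((x+y)^n-x^n-y^n\bigr).\tag{2}$$
Here $tr$ is the projection to cyclic words.

Such a derivation differs from $D_{g-h}$ by an inner derivation. Thus $\psi=g-h$ identifies $\mathfrak{krv}$ with a Lie subalgebra of ${\rm Lie}[x,y]$ for the Poisson bracket, and we use this identification throughout. The injection of Alekseev and Torossian [1] sends $\psi\in\mathfrak{grt}$ to $h=\psi(z,x)$, $g=\psi(z,y)$. By (1), it becomes an inclusion.

The double shuffle Lie algebra $\mathfrak{ds}$ lies between these two. The injection $\mathfrak{grt}\hookrightarrow\mathfrak{ds}$ is due to Furusho [7], and the compatible injection $\mathfrak{ds}\hookrightarrow\mathfrak{krv}$ to Schneps [14], [15] and Enriquez–Furusho [5]. Alekseev and Torossian conjectured that $\mathfrak{grt}=\mathfrak{krv}$, and Naef and Willwacher [11] checked this by computer up to degree 29.

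By theorems of Brown [2] and OpenAI [12], $\mathfrak{grt}$ is free on one generator in each odd degree $\ge3$; see also [6], [16]. Hence
$$d_n:=\dim\mathfrak{grt}_n\sim\rho^n/n.$$
The upper bound in [12] uses the pentagon relation, so it does not apply to $\mathfrak{krv}$. We show that an upper bound for $\mathfrak{krv}$ with the right exponent would already be exact in every degree.

**Theorem 1.** *Let $\mathfrak g$ be a graded Lie algebra with $\mathfrak{grt}\subset\mathfrak g\subset\mathfrak{krv}$. If $\mathfrak g\ne\mathfrak{grt}$, then there is a real number $\lambda>\rho$ such that $\dim\mathfrak g_n\ge\lambda^n$ for all sufficiently large $n$.*

**Corollary.** *The following statements are equivalent.*

(a) *The injections $\mathfrak{grt}\hookrightarrow\mathfrak{ds}\hookrightarrow\mathfrak{krv}$ are isomorphisms.*

(b) *$\mathfrak{krv}_n=\mathfrak{grt}_n$ for infinitely many $n$.*

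(c) *$\liminf_n(\dim\mathfrak{krv}_n)^{1/n}\le\rho$.*

(d) *Every element of $\mathfrak{krv}$ satisfying (1) lies in $\mathfrak{grt}$.*

**Remark.** We have not been able to prove (c), so the conjecture stays open. The theorem rules out a sporadic failure: one extra element in one degree would make $\mathfrak{grt}_n$ an exponentially small part of $\mathfrak{krv}_n$ in all large degrees. This is not a formal consequence of freeness, as the product of $\mathfrak{grt}$ with a line shows. The proof uses the divergence of $\sum d_n\rho^{-n}$. The idea of deducing a growth gap from divergence at the critical exponent is familiar for discrete groups [3].

The proof takes place modulo 2. It rests on Theorem 2, which collects known results, and on Lemmas 3–7. We also use four standard facts, valid over any field (see [13]).

(F1) A Lie polynomial without linear terms is unchanged when a scalar is added to one letter, and it contains no power of a single letter.

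(F2) If every word of a nonzero Lie polynomial contains the letter $X$, then one of its words begins with $X$. This follows from the Lyndon basis.

(F3) In a graded free associative algebra, the centralizer of a nonzero homogeneous element of positive degree has dimension at most 1 in each degree. Indeed, leading words of commuting elements commute, so they are powers of one word. In a free Lie algebra, the centralizer of a free generator is the line it spans.

(F4) A graded subalgebra $L$ of a positively graded free Lie algebra is free on any homogeneous lift of a basis of $L/[L,L]$ (Shirshov–Witt).

**Reduction modulo 2.** Let $\bar{\mathfrak g}$ be the image of $\mathfrak g\cap\mathbb Z\langle x,y\rangle$ in $V=\mathbb F_2\langle x,y\rangle$. It consists of Lie polynomials and is closed under the Poisson bracket. It has the same dimension as $\mathfrak g$ in each degree.

Following [12], put
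$$A=x^2,\qquad B=y,\qquad C=[x,y],\qquad b_j=ad(C)^j(B).$$
Let $E\subset V$ be the subalgebra generated by $A,B,C$. The word *degree* alone always means degree in $x,y$.

**Theorem 2.** (i) *$E$ is free on $A,B,C$, and $V=E\oplus Ex$. Every Lie polynomial in $V$ of degree $\ge2$ lies in ${\rm Lie}[A,B,C]$.*

(ii) *The $b_j$, $j\ge0$, freely generate a Lie algebra $G$, and ${\rm Lie}[B,C]=\mathbb F_2C\oplus G$.*

(iii) *Let $\Phi:E\to\mathbb F_2\langle B,C\rangle$ be the substitution $A\mapsto0$. Then $\Phi$ maps $\overline{\mathfrak{grt}}$ bijectively onto $F={\rm Lie}[b_1,b_2,\ldots]$.*

Proof. The leading words of $A,B,C$ are $xx,y,xy$, and every word in $x,y$ is uniquely a product of these followed by $1$ or $x$. The rest of (i) and (ii) is Lazard elimination [16, Lemmas 2.1 and 2.3]. In (iii), injectivity and the inclusion in $F$ are [16, Theorem 2.2 and Lemma 2.3]. Surjectivity follows from Brown's lower bound [2]. $\square$

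Let $\theta$ and $\partial$ be the derivations of $E$ given by
$$\theta=ad(x):\ A\mapsto0,\ B\mapsto C,\ C\mapsto[A,B],\qquad\quad \partial:\ A\mapsto0,\ B\mapsto C,\ C\mapsto0.$$
So $\partial$ is the part of $\theta$ that preserves the $A$-degree, and $\partial F=0$.

If $E_+$ is the ideal of $E$ generated by $A$, then $E_+\oplus E_+x$ is the ideal $(x^2)$ of $V$. Hence
$$V/(x^2)=\mathbb F_2\langle B,C\rangle\oplus\mathbb F_2\langle B,C\rangle x.\tag{3}$$

In any characteristic, put $\delta_\psi=D_\psi+ad(\psi)$. This derivation maps $x\mapsto[\psi,x]$ and $y\mapsto0$, and $[\delta_\psi,\delta_\varphi]=\delta_{\{\psi,\varphi\}}$. Modulo 2 we have
$$\{\psi,\varphi\}=\delta_\psi\varphi+\delta_\varphi\psi+[\psi,\varphi],\qquad \delta_\psi:\ A\mapsto[A,\psi],\ \ B\mapsto0,\ \ C\mapsto[\theta\psi,B].\tag{4}$$

We first record some linear relations in characteristic zero. They are known, but we prove them to fix the signs. Part (ii) below comes from [14, Theorem 2.1]. Part (iii) is a Lie algebra form of one half of a theorem of Kawamura and Maesaka [9]. Identity (5) is the reduced coaction equation studied in [8]; see also [10].

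**Lemma 3.** *Let $\psi\in\mathfrak{krv}_n$.*

(i) *$nc=(\psi|x^{n-1}y)$. In particular, $c=0$ if $\psi$ is a Poisson bracket.*

(ii) *$\psi_x-\psi_y=\psi^x-\psi^y$.*

(iii) *Put $\zeta(k_1,\ldots,k_r)=(-1)^r(\psi|x^{k_1-1}y\cdots x^{k_r-1}y)$. If $c=0$, then $\zeta((k)*\mathbf k)=0$ for every $k\ge1$ and every index $\mathbf k$, where $*$ is the stuffle product.*

Proof. Since $tr(h)=0$, the trace on the left of (2) equals $tr(\psi_yy)$. The coefficient of $tr(x^{n-1}y)$ gives (i).

Put $H=xh+yg=hx+gy$. The coefficients of $H$ are invariant under rotation of words, and $(\psi|w)=(H|yw-xw)$. So for a word $w$ of length $n-1$, both $(\psi|wx-wy)$ and $(\psi|xw-yw)$ equal $(H|(xy+yx-x^2-y^2)w)$. This proves (ii).

Now let $c=0$, and let $d$ be the derivation $x\mapsto x^2$, $y\mapsto y^2$. The coefficient of a word in $h_xx+g_yy$ is the coefficient in $H$ of that word with its last letter doubled. Summing over rotations, (2) gives $(H|d(u))=0$ for every word $u$ of length $n$. Taking $u=xw$ and $u=yw$, we get $(\psi|d(w))=(H|x^2w-y^2w)$. We also have
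$$(\psi|wx)=(H|xyw-x^2w),\qquad(\psi|yw)=(H|y^2w-xyw).$$
Adding these three equalities gives
$$(\psi\,|\,d(w)+wx+yw)=0.\tag{5}$$

Put $\psi_r(v_0,\ldots,v_r)=\sum(\psi|x^{i_0}y\cdots yx^{i_r})\,v_0^{i_0}\cdots v_r^{i_r}$. By (F1), $\psi_r$ is invariant under simultaneous translation of its variables, and $\psi$ vanishes on the shuffle of $x$ with $w$. Subtracting this shuffle from (5) gives the case $t=0$ of
$$\sum_{j=0}^{r}\psi_{r+1}(v_0,\ldots,v_{j-1},t,v_j,\ldots,v_r)=\sum_{j=0}^{r-1}\frac{\psi_r-\psi_r|_{v_j=t}}{v_j-t}.$$
Translation invariance then gives it for all $t$. Set $v_r=0$ and take the coefficient of $t^{k-1}v_0^{k_1-1}\cdots v_{r-1}^{k_r-1}$ to obtain (iii). $\square$

**Lemma 4.** *Let $\psi\ne0$ be the reduction of a homogeneous integral element of $\mathfrak{krv}$, and suppose that $\Phi(\psi)=0$. Let $P$ be its component of lowest $A$-degree $a\ge1$. Then:*

(i) *$\partial P=0$, and $(P|uA)=(P|Au)$ for every word $u$ in $A,B,C$.*

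(ii) *If the integral element has $c=0$, then $(P|A^aw)=0$ for every word $w$ in $B,C$.*

Proof. (i) Write $\psi=\psi_AA+\psi_BB+\psi_CC=A\psi^A+B\psi^B+C\psi^C$. Then
$$\psi_x+\psi_y=(\psi_A+\psi_C)x+\psi_B+\psi_CB,\qquad \psi^x+\psi^y=x(\psi^A+\psi^C)+\psi^B+B\psi^C.$$
These are equal by Lemma 3(ii). Use $xu=ux+\theta u$, and compare the components of $A$-degree $a-1$ in $E\oplus Ex$. We find $P_A=P^A$ and $\partial(P^A)=0$.

The first equality is the asserted identity of coefficients. The second says that no word of the Lie polynomial $\partial P$ begins with $A$, so $\partial P=0$ by (F2).

(ii) Let $S_a$ be the sum of all indices $(2j_1,\ldots,2j_s)$ with $j_i\ge1$ and $\sum j_i=a$, and let $S_0$ be the empty index. In the stuffle algebra, viewed as the algebra of quasi-symmetric functions, $S_a$ is the complete symmetric function of the squared variables. Newton's identity reads
$$aS_a=\sum_{j=1}^a(2j)*S_{a-j}.$$
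By Lemma 3(iii), $\zeta(S_a*\mathbf k)=0$ over $\mathbb Q$. This relation has integer coefficients, so it also holds modulo 2.

Define the *order* of $x^{i_0}y\cdots yx^{i_r}$ to be $\sum\lfloor i_j/2\rfloor$. The words of $\psi$ have order at least $a$, and those of order $a$ come from $P$.

Take $\mathbf k$ with entries in $\{1,2\}$. A term of $S_a*\mathbf k$ with $s$ newly inserted entries corresponds to a word of order $a-s$. So only the terms with $s=0$ contribute, and
$$\sum_{j_1+\cdots+j_r=a,\ j_i\ge0}(P\,|\,x^{k_1-1+2j_1}y\cdots x^{k_r-1+2j_r}y)=0.\tag{6}$$
In (6) we may replace $P$ by $P'=P-P_AA$, none of whose words ends in $x^2$.

On words of order at least $a$, define a map $\pi_a$ to $V/(x^2)$ as follows. It reduces all exponents of $x$ modulo 2 if the order is $a$, and it is zero otherwise. These maps satisfy $\pi_{a+a'}(uu')=\pi_a(u)\pi_{a'}(u')$, because both sides vanish when two odd powers of $x$ meet. Hence $\pi_a(P')=P'(1,B,C)$.

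Equation (6) says that no word ending in $y$ occurs in $\pi_a(P')$. So this element lies in both summands of (3), and $P'(1,B,C)=0$.

Finally, for a word $w=\ell_1\cdots\ell_m$ in $B,C$, put
$$P_w(s_0,\ldots,s_m)=\sum(P|A^{i_0}\ell_1A^{i_1}\cdots\ell_mA^{i_m})\,s_0^{i_0}\cdots s_m^{i_m}.$$
This polynomial is translation invariant by (F1). Therefore
$$(P|wA^a)=P_w(0,\ldots,0,1)=P_w(1,\ldots,1,0)=(P'(1,B,C)\,|\,w)=0.$$
By (i), $(P|A^aw)=(P|wA^a)$. $\square$

If $\bar{\mathfrak g}$ is larger than $\overline{\mathfrak{grt}}$, then on $\bar{\mathfrak g}$ the map $\Phi$ has either an image larger than $F$ or a nonzero kernel. Lemma 5 treats the first case, and Lemma 7 the second.

**Lemma 5.** *If $\Phi(\bar{\mathfrak g})\ne F$, then $\bar{\mathfrak g}$ contains a free Lie algebra with homogeneous generators of degrees $3,5,7,\ldots$ and one additional homogeneous generator.*

Proof. Put $\mathfrak q=\Phi(\bar{\mathfrak g})$, so that $F\subset\mathfrak q\subset G$. For $f\in\mathfrak q$, let $\bar\delta_f$ be the derivation $B\mapsto0$, $C\mapsto[\partial f,B]$. By (4), the Poisson bracket induces on $\mathfrak q$ the bracket
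$$\bar\delta_ff'+\bar\delta_{f'}f+[f,f'].$$
On $\mathfrak q\cap\ker\partial$ this is the ordinary bracket. We first show that $\mathfrak q\cap\ker\partial\ne F$.

Choose a homogeneous $f\in\mathfrak q\setminus F$ and put $\eta=\bar\delta_f+ad(f)$. Since $\partial F=0$, the formula for the bracket gives $\eta(F)\subset\mathfrak q$. We have
$$\eta B=[B,f],\qquad\eta C=[C,f]+[B,\partial f],\qquad\eta b_1=[b_1,f]+[B,[B,\partial f]].\tag{7}$$
Thus $\eta C=\partial(\eta B)$. As $\partial^2=0$, the derivation $\eta$ commutes with $\partial$. So $\eta b_1$ and $\eta b_2$ lie in $\mathfrak q\cap\ker\partial$.

Suppose that both lie in $F$. Since $[C,F]\subset F$, we get $[\eta C,b_1]=\eta b_2+[C,\eta b_1]\in F$. Grade $G$ by the number of letters $b_0$. The components of $\eta C$ of positive $b_0$-degree commute with $b_1$, so they vanish by (F3). Hence $\eta C\in F$.

Let $f_j$ be the component of $f$ of highest $b_0$-degree $j\ge1$. The operator $ad(C)$ does not raise the $b_0$-degree, so $\partial f$ has $b_0$-degree at most $j-1$. The component of $b_0$-degree $j+1$ of $\eta b_1$ is therefore $[B,[B,(\partial f)_{j-1}]]$. It vanishes, so $(\partial f)_{j-1}=0$ by (F3).

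By (7), the component of $b_0$-degree $j$ of $\eta C$ is now $Nf_j$, where $N$ is the derivation $b_0\mapsto0$, $b_i\mapsto b_{i+1}$ for $i\ge1$. So $Nf_j=0$. Consider the words with $b_0$ in prescribed positions and with $r\ge1$ other letters. Their span is a polynomial ring in $r$ variables, on which $N$ is multiplication by the sum of the variables. Thus $N$ is injective there, and $f_j$ is a multiple of $b_0^j$. This is impossible for a nonzero Lie polynomial of degree $\ge3$.

So there is a homogeneous $f'\in\mathfrak q\cap\ker\partial$ outside $F$. Let $L\subset G$ be the subalgebra generated by $F$ and $f'$ for the ordinary bracket. It is contained in $\mathfrak q\cap\ker\partial$.

The elements $f',b_1,b_2,\ldots$ are linearly independent modulo $[L,L]$. Indeed, in the degree of $f'$ we have $[L,L]\subset F$, and the $b_i$ are independent even modulo $[G,G]$. By (F4) they freely generate $L$. Homogeneous lifts of them to $\bar{\mathfrak g}$ are then free for the Poisson bracket. $\square$

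**Lemma 6.** *Over any field, let $P_1,\ldots,P_k$ be nonzero Lie polynomials without linear terms, all of whose words contain a letter $X$. Let $e_i$ be the largest number of initial letters $X$ in a word of $P_i$. Write $P_i=X^{e_i}R_i+\cdots$, where dots stand for words with fewer initial letters $X$. Let $\epsilon_i$ be the derivation that maps $X\mapsto[X,P_i]$ and kills the other letters. Then*
$$\epsilon_k\cdots\epsilon_1(X)=X^{1+e_1+\cdots+e_k}R_k\cdots R_1+\cdots.$$

Proof. We have $e_i\ge1$ by (F2). By (F1), every word of $R_i$ begins with a letter other than $X$. If $v$ is empty or begins with such a letter, then
$$\epsilon_i(X^mv)=X^mP_iv-P_iX^mv+X^m\epsilon_i(v).$$
The three terms have at most $m+e_i$, $e_i$ and $m$ initial letters $X$ respectively. For $m\ge1$, the part with $m+e_i$ initial letters $X$ is $X^{m+e_i}R_iv$. Induction on $k$ finishes the proof. $\square$

**Lemma 7.** *Suppose that $\bar{\mathfrak g}\cap\ker\Phi$ contains a nonzero element of degree $n$. Then $\bar{\mathfrak g}$ contains a free Lie algebra with $\max(d_m-1,0)$ generators in degree $m+n$ for each $m\ge3$.*

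Proof. Let $\psi$ be such an element, and let $P$ be its component of lowest $A$-degree $a\ge1$. For homogeneous $f\in F$, let $\sigma_f\in\overline{\mathfrak{grt}}$ be its preimage under $\Phi$, and put $\psi_f=\{\sigma_f,\psi\}\in\bar{\mathfrak g}$. We will choose the free generators among the $\psi_f$.

*The lowest component of $\psi_f$.* Since $\partial P=0$, formula (4) shows that $\delta_\psi(\sigma_f)$ has $A$-degree at least $a+1$. Since $\partial f=0$, the part of $\delta_{\sigma_f}$ that preserves the $A$-degree maps $A\mapsto[A,f]$ and kills $B,C$. Adding $ad(f)$, we obtain
$$\psi_f=P_f+(\text{terms of $A$-degree}>a),$$
where $P_f$ is the image of $P$ under the derivation
$$A\mapsto0,\qquad B\mapsto[f,B],\qquad C\mapsto[f,C].\tag{8}$$

*An order on words.* Define the *pattern* of a word in $A,B,C$ to be the sequence $(p_1,p_2,\ldots)$, where $p_i$ is the total degree of the letters $B,C$ to the left of the $i$-th $A$. Among words of given degree and $A$-degree, compare patterns lexicographically, and break ties by dictionary order. This order is preserved by left and right multiplication by a word. We call the smallest word of a polynomial its *leading word*. For polynomials homogeneous in both degrees, the leading word of a product is then the product of the leading words.

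Let $p=(p_1,\ldots,p_a)$ be the smallest pattern in $P$, and let $e$ be the number of its zero entries. By (F2), $e\ge1$. No word of $P$ with pattern $p$ ends in $A$. Otherwise Lemma 4(i) would let us move this $A$ to the front, giving a word of $P$ with a smaller pattern. So the part of $P$ with pattern $p$ is
$$\sum_u uA\,w_u,$$
where the $u$ are distinct words and the $w_u\in\mathbb F_2\langle B,C\rangle$ are nonzero and homogeneous of positive degree.

*Choice of generators.* When (8) acts on a letter to the left of the last $A$, it increases the pattern. So every pattern in $P_f$ is at least $p$, and the part with pattern $p$ is
$$\sum_u uA\,[f,w_u].$$
By (F3), this linear function of $f\in F_m$ has rank at least $d_m-1$. By Gaussian elimination, choose $\max(d_m-1,0)$ elements of $F_m$ for which the $P_f$ have distinct leading words, all of pattern $p$. Let $\Lambda$ be the union of these sets over all $m$.

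Each $\psi_f$ is the reduction of an integral Poisson bracket, so Lemmas 3(i) and 4 apply to it for $f\in\Lambda$. They give $\partial P_f=0$ and $e<a$. Hence the leading word of $P_f$ is $A^er_f$, where $r_f$ contains exactly $a-e\ge1$ letters $A$, and its part before the first $A$ has degree $p_{e+1}$.

Neither of these two numbers depends on $f$. So a concatenation $r_{f_k}\cdots r_{f_1}$ determines $f_1,\ldots,f_k$: counting letters $A$ locates the first $A$ of each factor, and that factor begins at degree $p_{e+1}$ to its left.

*Freeness.* Since $\partial P_f=0$, the derivation $\delta_{\psi_f}$ raises the $A$-degree by at least $a$. Its part raising the $A$-degree by exactly $a$ maps $A\mapsto[A,P_f]$ and kills $B,C$. By Lemma 6, for $f_i\in\Lambda$ the element
$$\delta_{\psi_{f_k}}\cdots\delta_{\psi_{f_1}}(A)$$
has lowest $A$-degree $ka+1$, and the leading word of that component is $A^{ke+1}r_{f_k}\cdots r_{f_1}$.

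These leading words are all distinct. If there were a homogeneous linear relation among products of the $\delta_{\psi_f}$, we could apply it to $A$ and look at the products of least length to get a contradiction. So the $\delta_{\psi_f}$, $f\in\Lambda$, generate a free associative algebra, and the $\psi_f$ generate a free Lie algebra. $\square$

**Proof of Theorem 1.** If $\mathfrak g\ne\mathfrak{grt}$, then $\bar{\mathfrak g}\ne\overline{\mathfrak{grt}}$ by dimension. By Theorem 2(iii), either $\Phi(\bar{\mathfrak g})\ne F$ or $\bar{\mathfrak g}\cap\ker\Phi\ne0$. So Lemma 5 or Lemma 7 provides a free Lie subalgebra of $\bar{\mathfrak g}$. Let $n_i$ be the degrees of its generators.

In the first case, $\sum\rho^{-n_i}>1$, because $\sum_{j\ge1}\rho^{-2j-1}=1$ and there is one more generator. In the second case, $\sum\rho^{-n_i}=\infty$, because $d_m\sim\rho^m/m$. In both cases the $n_i$ have greatest common divisor 1.

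Keep a finite set of generators whose degrees still have greatest common divisor 1 and for which $T(t)=\sum t^{n_i}$ satisfies $T(1/\rho)>1$. The positive root $1/\mu$ of $T(t)=1$ then has $\mu>\rho$. This root is simple, and all other roots have strictly larger modulus. By Witt's formula, the free Lie algebra on these generators has dimension asymptotic to $\mu^n/n$ in degree $n$.

Since $\dim\mathfrak g_n=\dim\bar{\mathfrak g}_n$, any $\lambda$ with $\rho<\lambda<\mu$ has the required property. $\square$

**Proof of the Corollary.** The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) and (a)$\Rightarrow$(d) are clear, and (c)$\Rightarrow$(a) is Theorem 1. It remains to prove (d)$\Rightarrow$(c).

We first bound centralizers for the Poisson bracket over $\mathbb C$. Let $\psi$ and $\varphi$ be nonzero homogeneous Lie polynomials of degree $\ge3$ with $\{\psi,\varphi\}=0$. Write $\psi=x^eR+\cdots$ and $\varphi=x^{e'}R'+\cdots$ as in Lemma 6. Applying that lemma to $\delta_\psi\delta_\varphi(x)=\delta_\varphi\delta_\psi(x)$ gives $RR'=R'R$. By (F3), for given $\psi$, $\deg\varphi$ and $e'$, the polynomial $R'$ is determined up to a scalar. So the centralizer of $\psi$ has dimension at most $n$ in degree $n$.

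Next we recall the action of $S_3$ on $\mathfrak{krv}$. Modulo inner derivations, the first condition in (2) describes the derivations $D$ with $D(\ell)=[\ell,u_\ell]$ for $\ell=x,y,z$, and then $\psi=u_y-u_x$. The trace on the left of (2) equals $tr(D(x)_x+D(y)_y)$. This expression vanishes on inner derivations and is independent of the choice of linear coordinates.

For odd $n$, the right side of the trace condition is $-c\,tr(x^n+y^n+z^n)$. For even $n$ it is zero. Indeed, Lemma 3(ii) gives $(\psi|x^{n-1}y)=(\psi|yx^{n-1})$, while these coefficients are opposite in a Lie polynomial of even degree, so $c=0$ by Lemma 3(i).

Hence permutations of $x,y,z$ act on $\mathfrak{krv}$ by graded Lie automorphisms. If $\psi$ is invariant, then $\psi(\ell,\ell')=u_{\ell'}-u_\ell$ for all distinct $\ell,\ell'\in\{x,y,z\}$, so $\psi$ satisfies (1). By (d), the invariant elements of degree $n$ therefore form a space of dimension $O(\rho^n)$.

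Finally, let $\tau$ be a graded automorphism of finite order of a subalgebra $\mathfrak h\subset\mathfrak{krv}$, and suppose that $\dim\mathfrak h^\tau_n=O(\rho^n)$. If $\chi$ is an eigenvalue of $\tau$ on $\mathfrak h\otimes\mathbb C$, then so is $\bar\chi=\chi^{-1}$. Choose an eigenvector for $\chi^{-1}$ of some degree $m$. Bracketing with it maps the $\chi$-eigenspace in degree $n$ to $\mathfrak h^\tau_{n+m}\otimes\mathbb C$, with kernel of dimension at most $n$. Hence $\dim\mathfrak h_n=O(\rho^n)$.

Apply this first to a transposition acting on the invariants of a 3-cycle, and then to the 3-cycle acting on $\mathfrak{krv}$. We obtain $\dim\mathfrak{krv}_n=O(\rho^n)$, which proves (c). $\square$
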